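\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\Mm}{\mathcal{M}^-}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[An absolute exponent in stochastic homogenization]{Error estimates with an absolute exponent for the stochastic homogenization of nonconvex uniformly elliptic equations}
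\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that fully nonlinear uniformly elliptic equations with a finite range of dependence homogenize at the rate $\ep^\gamma$ for every $\gamma<1/6$, and for every $\gamma<1/4$ if the medium is a local function of independent random variables. These exponents depend neither on the dimension nor on the ellipticity constants. The nonlinearity need not be convex or differentiable, and the homogenized solution may be singular.
\end{abstract}
\maketitle

\section{Introduction}
We estimate the distance between the viscosity solution $u^\ep$ of
\begin{equation}\label{eq:ep}
F(D^2u^\ep,x/\ep)=f(x)\ \text{ in }U\subset\rr^n,\qquad u^\ep=g\ \text{ on }\partial U,
\end{equation}
where the nonlinearity $F$ is random, and the solution $u$ of the homogenized problem
\begin{equation}\label{eq:hom}
\bar F(D^2u)=f(x)\ \text{ in }U,\qquad u=g\ \text{ on }\partial U.
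\end{equation}
We show that it is bounded by a power of $\ep$ whose exponent is an absolute constant.

Let $n\ge2$, let $\mathcal S_n$ be the space of symmetric matrices, and fix $0<\lambda\le\Lambda$, $\kappa>0$ and $\alpha_0\in(1/2,1]$. The Pucci operators $\Mp(M)$ and $\Mm(M)$ are the maximum and the minimum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$. We denote by $\Omega$ the set of all $F:\mathcal S_n\times\rr^n\to\rr$ such that, for all values of the arguments,
\begin{enumerate}[({F}1)]
\item $\Mm(M-M')\le F(M,y)-F(M',y)\le\Mp(M-M')$; and
\item $|F(0,y)|\le\kappa$ and $|F(M,y)-F(M,z)|\le\kappa(1+\|M\|)|y-z|^{\alpha_0}$.
\end{enumerate}
This set is compact for locally uniform convergence. The medium is a Borel probability measure $\pp$ on $\Omega$. We assume, for some $\ell\ge1$:
\begin{enumerate}[({P}1)]
\item $\pp$ is invariant under translations of $y$ by vectors of $\zz^n$; and
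\item the restrictions of $F$ to two subsets of $\rr^n$ at distance at least $\ell$ are independent.
\end{enumerate}
The exponents improve under the following additional condition:
\begin{enumerate}
\item[(P3)] there are independent random variables $(\xi_z)_{z\in\zz^n}$, with values in a Polish space, such that $F(\cdot,y)$ is a Borel function of $(\xi_z)_{|z-y|\le\ell}$ for each $y$.
\end{enumerate}
All of these hold for the Isaacs operator of a game played on a random checkerboard,
\[
F(M,y)=\sup_\alpha\inf_\beta\sum_{z\in\zz^n}\varphi(y-z)\big(\tr(A_z^{\alpha\beta}M)+c_z^{\alpha\beta}\big).
\]
Here the functions $\varphi(\cdot-z)$ form a smooth, compactly supported partition of unity, and the families $(A_z^{\alpha\beta},c_z^{\alpha\beta})_{\alpha,\beta}$ are bounded, uniformly elliptic and i.i.d.\ in $z$. Concerning the data, we assume:
\begin{enumerate}
\item[(G1)] $U$ is a bounded smooth domain, $f\in C^{0,1}(U)$ and $g\in C^{0,1}(\partial U)$.
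\end{enumerate}

Here is our main result.

\begin{thm}\label{thm:main}
Assume (F1), (F2), (P1), (P2) and (G1), and let $0<\gamma<1/6$. There are positive constants $C$ and $c$ such that, for all $\ep\in(0,1]$,
\[
\pp\Big[\sup_U|u^\ep-u|>C\ep^\gamma\Big]\le C\exp(-\ep^{-c}).
\]
If (P3) also holds, the same is true for every $\gamma<1/4$.
\end{thm}

The convergence of $u^\ep$ to $u$ was proved for nonlinear equations by Caffarelli, Souganidis and Wang \cite{CSW}. Caffarelli and Souganidis \cite{CS2} obtained the rate $\exp(-c|\log\ep|^{1/2})$. Armstrong and Smart \cite{AS} obtained the rate $\ep^\alpha$, with a small unspecified $\alpha>0$ that depends on $n$ and $\Lambda/\lambda$. To our knowledge this has remained the best estimate for general nonlinear equations.

The exponent is lost in two places. First, the error for quadratic boundary data is shown to decrease by some unspecified factor from one scale to the next. Second, one passes from quadratic to general data by comparing a solution with a \emph{$\delta$-solution}, that is, a function that can be tested only by paraboloids that touch it on a ball of radius $\delta$. This comparison is due to Caffarelli and Souganidis \cite{CS1,CS2}. Turanova \cite{T} extended it to equations that depend on $x$; see also Krylov \cite{K2} for finite difference schemes. It rests on second order expansions outside sets of small Lebesgue measure. These come from the $W^{2,\sigma}$ estimate, whose exponent tends to zero as $\Lambda/\lambda\to\infty$ \cite{ASS}.

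We replace both steps. In the deterministic step, we measure the set where $u$ has no good expansion by the time that a suitable martingale $X$ spends in it. The martingale is chosen so that $Du(X)$ is also a martingale. Along such a process, the third derivatives of $u$ are essentially integrable to the power $1/2$, whatever the dimension and the ellipticity (Proposition \ref{prop:mart}).

In the probabilistic step, we use that two events of fixed positive probability can be joined by changing the medium in a fraction $L^{-n/2}$ of $L^n$ independent blocks. The Alexandrov--Bakelman--Pucci (ABP) estimate raises this fraction to the power $1/n$, so the dimension cancels. The effect of changing one block is controlled by the deterministic step. This yields an iteration that improves the exponent of \cite{AS}, however small it is.

\begin{rem}
The constants $C$ and $c$ do depend on $n$, $\lambda$ and $\Lambda$, and part of the proof is by compactness. We do not claim that $1/6$ and $1/4$ are optimal.
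\end{rem}

The estimate in \cite{AS} fails with probability at most $C\exp(-\ep^{-p})$, for any given $p<n$, and has an exponent of the form $c_0(n,\Lambda/\lambda)(n-p)$. We also make this statement explicit.

\begin{thm}\label{thm:tail}
Assume (F1), (F2), (P1), (P2) and (G1), and let $0<p<n$ and $0<\gamma<1/7$. There is a constant $C$ such that, for all $\ep\in(0,1]$,
\[
\pp\Big[\sup_U|u^\ep-u|>C\ep^{\gamma(1-p/n)}\Big]\le C\exp(-\ep^{-p}).
\]
If (P3) also holds, the same is true for every $\gamma<1/5$.
\end{thm}

This exponent is optimal up to an absolute factor. Indeed, let $F(M,y)=\tr M-\sum_z\xi_z\varphi(y-z)$ with independent symmetric signs $\xi_z$. With probability at least $\exp(-\ep^{-p}/2)$ we have $\Delta(u^\ep-u)=1$ in a ball of radius $c\ep^{1-p/n}$. Hence Theorem \ref{thm:tail} is false for $\gamma>2$.

Optimal rates are known in settings with more structure. We mention Gloria and Otto \cite{GO} and Fischer and Neukamm \cite{FN} for equations in divergence form, and Armstrong and Lin \cite{AL} for linear equations in nondivergence form. The idea of combining concentration inequalities with regularity at large scales comes from this line of work. Concentration was also used by Feldman, Kim and Souganidis \cite{FKS} for nonlinear equations with random boundary data. The argument of \cite{AL} needs Green's functions and $C^{1,1}$ estimates. Neither is available here, since even homogeneous nonconvex equations have solutions with unbounded Hessian \cite{NV}.

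Section \ref{sec:prelim} collects known results and outlines the proof. Section \ref{sec:mart} contains the estimates along martingales, which we use in Section \ref{sec:local} to prove a local error estimate. In Section \ref{sec:corr} we estimate the correctors. The two theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries and outline}\label{sec:prelim}

\subsection{Notation}
Equations and inequalities are understood in the viscosity sense. We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\|w\|_V=\sup_V|w|$. The letter $l$ denotes affine functions and $Q$ denotes polynomials of degree at most two. The class $S(V)$ consists of the continuous $w$ with $\Mm(D^2w)\le0\le\Mp(D^2w)$ in $V$. The constants $C,c>0$ may depend on $n,\lambda,\Lambda,\kappa,\ell$, and on the exponents and constants in the hypotheses of the statement being proved.

\subsection{Known results}
For $F\in\Omega$ the comparison principle holds, and the Dirichlet problem is solvable in smooth bounded domains \cite{IL}. A standard consequence of comparison is that, for continuous functions,
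\begin{equation}\label{diff}
F(D^2v_1,y)\ge f_1\ \text{ and }\ F(D^2v_2,y)\le f_2\quad\Longrightarrow\quad \Mp(D^2(v_1-v_2))\ge f_1-f_2 .
\end{equation}
We often use this without comment. For $w\in C(\bar B_r(x))$ and $t\ge0$, comparison with paraboloids gives
\begin{equation}\label{parab}
\begin{aligned}
\Mp(D^2w)\ge t\quad&\Longrightarrow\quad \max_{\partial B_r(x)}w\ge w(x)+\frac{tr^2}{2n\Lambda},\\
\Mp(D^2w)\ge -t\quad&\Longrightarrow\quad w(y)\le\max_{\partial B_r(x)}w+\frac{t(r^2-|y-x|^2)}{2n\lambda}.
\end{aligned}
\end{equation}

We use the following facts from \cite{CC}. Functions that satisfy both Pucci inequalities with bounded right-hand sides obey interior H\"older estimates. If $G$ satisfies (F1) and does not depend on $y$, then solutions of $G(D^2u)=f$ with $f$ bounded obey interior $C^{1,\alpha}$ estimates, and $\partial_eu\in S$ for all $e$ if $f$ is constant. Finally, let $k\ge0$ be Lipschitz. By the Evans--Krylov, Schauder and ABP estimates, there is $\psi\in C^2(B_r)\cap C(\bar B_r)$ with
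\begin{equation}\label{abp}
\Mp(D^2\psi)=-k\ \text{ in }B_r,\qquad 0\le\psi\le Cr\|k\|_{L^n(B_r)}.
\end{equation}

The next lemma will turn local approximations into global estimates.

\begin{lem}\label{lem:max}
Let $t>0$ and $w,\psi\in C(B_r(x))$. Suppose that $\|w-\tilde w\|_{B_r(x)}\le tr^2$ for some $\tilde w\in S(B_r(x))$, and that $\Mp(D^2\psi)\le-17n\Lambda t$ in $B_r(x)$. Then $w-\psi$ does not attain its maximum over $B_r(x)$ at $x$.
\end{lem}
\begin{proof}
By \eqref{diff} and \eqref{parab}, the maximum of $\tilde w-\psi$ on $\partial B_{r/2}(x)$ exceeds its value at $x$ by at least $17tr^2/8>2tr^2$.
\end{proof}

Under (P1) and (P2), the effective operator $\bar F$ belongs to $\Omega$ and does not depend on $y$. Our iteration starts from the main theorem of \cite{AS}.

\begin{prop}[Armstrong and Smart]\label{prop:AS}
Assume (F1), (F2), (P1), (P2) and (G1), and let $0<p<n$. There are $\alpha=\alpha(p,n,\lambda,\Lambda)>0$ and a constant $C$, which depends only on $p,n,\lambda,\Lambda,\kappa,\ell,U$ and the Lipschitz norms of $f$ and $g$, such that
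\[
\pp\Big[\sup_U|u^\ep-u|\ge C\ep^\alpha\Big]\le C\exp(-\ep^{-p})\quad\text{for }\ep\in(0,1].
\]
\end{prop}

\subsection{Correctors in balls}\label{sub:corr}
For $M\in\mathcal S_n$, let $\chi=\chi_{M,x,r}$ solve
\[
F(M+D^2\chi,y)=\bar F(M)\ \text{ in }B_r(x),\qquad\chi=0\ \text{ on }\partial B_r(x),
\]
and set
\[
\cE(M,x,r)=\frac{\|\chi_{M,x,r}\|_{B_r(x)}}{r^2(1+\|M\|)}.
\]
By comparison, $\cE\le C$. Moreover, if $B_r(x)\subset B_{r'}(x')$, then
\begin{equation}\label{nested}
\|\chi_{M,x,r}\|_{B_r(x)}\le2\|\chi_{M',x',r'}\|_{B_{r'}(x')}+Cr^2\|M-M'\|.
\end{equation}

\begin{defn}
An exponent $a\in(0,1/2)$ is \emph{attained} if there are $C,c>0$ such that
\begin{equation}\label{attained}
\pp[\cE(M,0,R)>CR^{-a}]\le C\exp(-R^c)\quad\text{for all }M\in\mathcal S_n,\ R\ge1.
\end{equation}
For $\delta\ge1$ and $N\ge2$, we let $\cG(a,\delta,N)$ be the set of $F\in\Omega$ such that
\[
\cE(M,x,r)\le(\delta/r)^a\quad\text{whenever }B_r(x)\subset B_N,\ r\ge\delta,\ \|M\|\le N^4 .
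\]
\end{defn}

Given $M$, put $t=1+\|M\|$ and
\[
F^M(Y,y)=t^{-1}\big(F(M+tY,y)-\bar F(M)\big).
\]
This random operator satisfies the same hypotheses as $F$, with $\kappa$ replaced by a constant that does not depend on $M$. Its effective operator is $t^{-1}(\bar F(M+tY)-\bar F(M))$, and its correctors are $t^{-1}\chi_{M+tY,x,r}$. Since $1+\|M+tY\|\le t(1+\|Y\|)$, it inherits \eqref{attained} with the same constants. Therefore, to estimate $\cE(M,0,R)$ uniformly in $M$, we may assume
\begin{equation}\label{normal}
M=0\quad\text{and}\quad\bar F(0)=0.
\end{equation}
In particular, Proposition \ref{prop:AS} with $U=B_1$, $f=g=0$ and $\ep=1/R$ shows that \emph{some exponent is attained}.

\begin{lem}\label{lem:good}
Let $a\in(0,1/2)$ and $\delta\ge1$. Suppose that $\pp[\cE(M,0,r)>C_0(\delta/r)^a]\le q$ for all $M$ and all $r\ge\delta$. Then $\pp[\cG(a,C\delta,N)]\ge1-N^Cq$ for all $N\ge2$. If $a$ is attained, this applies with $q=C\exp(-\delta^c)$.
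\end{lem}
\begin{proof}
Let $M'$ range over an $N^{-1}$-net of $\{\|M\|\le N^4\}$, let $x'$ range over $\zz^n\cap B_{2N}$, and let $r'$ range over the integers in $[\delta,3N]$. There are at most $N^C$ such triples. By (P1), all of them satisfy $\cE(M',x',r')\le C_0(\delta/r')^a$ outside an event of probability $N^Cq$. Each ball $B_r(x)\subset B_N$ with $r\ge\sqrt n\,\delta$ lies in some $B_{r'}(x')$ with $2r\le r'\le3r$. Then \eqref{nested} gives $\cE(M,x,r)\le C(\delta/r)^a+C/N\le(C\delta/r)^a$.
\end{proof}

\subsection{Outline of the proof of the main results}
Suppose that $a$ is attained, and ignore arbitrarily small losses in the exponents. Proposition \ref{prop:local} says that every solution in a ball of radius $r$ is close to a solution of the effective equation, with relative error $r^{-a/(1+a)}$.

To improve $a$, we consider the solution $\phi_R$ of $R^{-2}\phi_R=F(D^2\phi_R,y)$ under the normalization \eqref{normal}. It has size $R^{2-a}$. A Lipschitz estimate at large scales shows that its second differences at the scale $r=R^{1-a}$ are bounded. Changing the medium near a point therefore has the same effect as a right-hand side of size $r^{-a/(1+a)}$ in a ball of radius $r$. Concentration and the ABP estimate gain a further factor $(r/R)^\nu$, where
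\begin{equation}\label{nu}
\nu=1/2\ \text{ if (P3) holds},\qquad\nu=1/3\ \text{ otherwise}.
\end{equation}
Thus $a$ can be replaced by $a(1-a)/(1+a)+\nu a$. The positive fixed point of this map satisfies $a/(1+a)=\nu/2$, which is the exponent in Theorem \ref{thm:main}.

\section{Estimates along martingales}\label{sec:mart}

This section does not involve the random medium, and $\EE$ denotes expectation on an auxiliary filtered probability space. A continuous martingale $X$ in $\rr^n$ is \emph{admissible} if $2\lambda I\le d\langle X\rangle_t/dt\le2\Lambda I$. Let $u$ be $C^1$ on a closed ball $\bar B$. A \emph{$u$-pair in $\bar B$} consists of an admissible $X$ and a stopping time $\tau$ such that $X_t\in\bar B$ for $t\le\tau$ and $Du(X_{t\wedge\tau})$ is a martingale. This notion does not change if we add a quadratic polynomial to $u$.

We use the following standard facts; see \cite{K1,SV} for background.
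\begin{enumerate}[({M}1)]
\item The exit time $T$ from $B_s(X_0)$ satisfies $cs^2\le\EE T\le Cs^2$ and $\EE T^2\le Cs^4$. This follows from It\^o's formula for $|x|^2$.
\item If $y\in\bar B_{2s}(X_0)$ and $0<\varrho<1$, then $X$ reaches $\bar B_{\varrho s}(y)$ before leaving $B_{3s}(X_0)$ with probability at least $c(\varrho)>0$. This follows from It\^o's formula for $|x-z|^{-q}$, with $q$ large, along a chain of balls.
\item Admissibility is preserved by mixtures, by concatenation, and by conditioning at a stopping time. In particular, (M1) and (M2) hold conditionally.
\item Let $X^j$ be admissible and stay in $\bar B$ up to stopping times $\tau^j$. A subsequence of $(X^j,\tau^j)$ converges in law to a pair $(X,\tau)$ of the same kind. If $g_j\to g$ in $C(\bar B)$, then $\EE\int_0^{\tau^j}g_j(X^j_t)\,dt\to\EE\int_0^\tau g(X_t)\,dt$. If, in addition, $g_j(X^j_{t\wedge\tau^j})$ is uniformly within $o(1)$ of a martingale, then $g(X_{t\wedge\tau})$ is a martingale. This follows from tightness and (M1); in the limit one uses the filtration generated by $(X_t,t\wedge\tau)$.
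\end{enumerate}

Let $\cU(B)$ be the set of $u\in C^1(B)$ such that $\partial_eu\in S(B)$ for every $e\in\rr^n$. We define
\[
o(x,s)=\sup_{y,z\in B_s(x)}|Du(y)-Du(z)|,\quad b_e(x,s)=\inf_l\|\partial_eu-l\|_{B_s(x)},\quad b(x,s)=\sup_{|e|=1}b_e(x,s).
\]
These quantities are monotone under inclusion of balls. For smooth $u$, they are of order $s|D^2u|$ and $s^2|D^3u|$. We note that
\begin{equation}\label{quad}
\inf_Q\|Du-DQ\|_{B_s(x)}\le Cb(x,s).
\end{equation}
Indeed, $Du$ is within $Cb$ of an affine map. Testing $\partial_i\partial_ju=\partial_j\partial_iu$ against a bump function shows that the antisymmetric part of the matrix of this map is at most $Cb/s$.

\begin{prop}\label{prop:mart}
Let $0<\sigma<1$. If $u\in\cU(B_1)$, $(X,\tau)$ is a $u$-pair in $\bar B_{1/2}$, and $0<s\le1/2$, then
\begin{align}
\EE\int_0^\tau o(X_t,s)^2\,dt&\le Cs^2\,o(0,1)^2,\label{mart2}\\
\EE\int_0^\tau b(X_t,s)^{1/2}\,dt&\le Cs^{1-\sigma}\,b(0,1)^{1/2}.\label{mart3}
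\end{align}
\end{prop}

The first estimate is in the spirit of Evans' adjoint method \cite{E2}. For the second we follow Krylov's idea \cite{K1} of bounding occupation times with a solution of the Monge--Amp\`ere equation, but we apply it to the martingale $(X,Du(X))$ in $\rr^{2n}$. This works where the graph of $Du$ is curved in every direction. Elsewhere $u$ nearly depends on fewer variables, and we use a dimension reduction of Federer type.

\subsection{An auxiliary lemma}
Fix a $u$-pair in $\bar B_{1/2}$, a radius $s\le1/10$ and a Borel set $\cN\subset\bar B_{1/2}$. Let $T_0=0$ and $x_i=X_{T_i}$. Let $T_{i+1}$ be the first exit time after $T_i$ from $B_{3s}(x_i)$ if $x_i\in\cN$, and from $B_s(x_i)$ otherwise. We write $\sum'$ for sums over the indices with $T_i<\tau$ and $x_i\in\cN$, and $\sum''$ for sums over those with $T_i<\tau$ and $x_i\notin\cN$.

\begin{lem}\label{lem:count}
(i) If $g(x,r)\in[0,1]$ is measurable and monotone under inclusion of the balls $B_r(x)$, then
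\[
\EE\sum\nolimits''s^2g(x_i,4s)\le C\,\EE\int_0^\tau g(X_t,5s)\,dt+Cs^2.
\]
(ii) Let $Z(x)$ be a linear function of $(x,Du(x))$, and let $\Psi$ be bounded and convex in a ball that contains $Z(B_1)$. Let $g\ge0$ be a Borel function on $\cN$ and $0<\varrho<1$. Suppose that for each $x\in\cN$ there are a supporting affine function $l$ of $\Psi$ at $Z(x)$ and a point $y\in\bar B_{2s}(x)$ such that $(\Psi-l)\circ Z\ge g(x)$ in $\bar B_{\varrho s}(y)$. Then
\[
\EE\sum\nolimits'g(x_i)\le C(\varrho)\big(\osc\Psi+\sup g\big).
\]
\end{lem}
\begin{proof}
(i) By (M1), the left-hand side is at most $C\,\EE\sum''\int_{T_i}^{T_{i+1}}g(x_i,4s)\,dt$. The integrand is at most $g(X_t,5s)$ for $t\le\tau$. The part of the last interval that lies beyond $\tau$ has expected length at most $Cs^2$.

(ii) The process $Y_t=\Psi(Z(X_{t\wedge\tau}))$ is a submartingale. Condition at a time $T_i<\tau$ with $x_i\in\cN$. Then $(\Psi-l)(Z(X_{t\wedge\tau}))$, $t\ge T_i$, is a nonnegative submartingale that starts from zero and has the same expected increments as $Y$. By (M2) and optional stopping,
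\[
\EE[Y_{T_{i+1}}-Y_{T_i}\mid\mathcal F_{T_i}]\ge g(x_i)\big(c(\varrho)-\mathbf P[\tau<T_{i+1}\mid\mathcal F_{T_i}]\big).
\]
For the other indices the left-hand side is nonnegative. We sum over $i$, and note that $T_i<\tau<T_{i+1}$ for at most one $i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mart}}
\begin{proof}
\textbf{Step one.} We prove \eqref{mart2}. We may assume $o(0,1)=1$ and $|Du|\le1$. Let $I(s)$ be the left-hand side. For $s\le1/10$ and a small $\mu>0$, take
\[
\cN=\{x\in\bar B_{1/2}:o(x,2s)>\mu\,o(x,4s)\}.
\]
If $x\in\cN$, there is $y\in\bar B_{2s}(x)$ with $|Du(y)-Du(x)|\ge\frac\mu2o(x,4s)$. By the H\"older estimate for $Du$, we have $|Du-Du(x)|\ge\frac\mu4o(x,4s)$ in $\bar B_{\varrho s}(y)$, where $\varrho=\varrho(\mu)$. Lemma \ref{lem:count}(ii) with $Z=Du$ and $\Psi(p)=|p|^2$ gives $\EE\sum'o(x_i,4s)^2\le C(\mu)$.

For $T_i\le t\le T_{i+1}$ we always have $o(X_t,s)\le o(x_i,4s)$, and we have $o(X_t,s)\le\mu\,o(x_i,4s)$ if $x_i\notin\cN$. Hence (M1) and Lemma \ref{lem:count}(i) give
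\[
I(s)\le C\mu^2I(5s)+C(\mu)s^2 .
\]
We choose $\mu$ with $C\mu^2\le1/50$ and iterate. Since $I\le C$, this proves \eqref{mart2}.

\textbf{Step two.} Let $\cU_k$ be the set of $u\in\cU$ for which there is a $k$-dimensional subspace $\Pi$ such that $\partial_eu$ is affine for all $e\perp\Pi$. Thus $\cU_n=\cU$. We prove \eqref{mart3} for $u\in\cU_k$ and all $\sigma$ by induction on $k$. For $k=0$ we have $b=0$.

Let $k\ge1$ and normalize $b(0,1)=1$. Let $\pi$ be the orthogonal projection onto $\Pi$. After subtracting a quadratic polynomial, we may assume that $u(x)$ depends only on $\pi x$ and, by \eqref{quad}, that $|Du|\le C$. Then $b_e(x,r)$ also depends on $x$ only through $\pi x$. For $s\le1/10$ and $\mu\in(0,1)$, we write $b_x=b(x,4s)$ and now take
\[
\cN=\{x\in\bar B_{1/2}:\ b_e(x,2s)>\mu b_x\text{ for every unit vector }e\in\Pi\}.
\]

We claim that there is $C_1$ with the following property. For every $L\ge1$ there is $\mu$, independent of $u$ and $s$, such that for every $x\in\bar B_{1/2}\setminus\cN$ and every $u$-pair $(X',\tau')$ in $\bar B_s(x)$,
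\begin{equation}\label{degenerate}
\EE\int_0^{\tau'}b(X'_t,s/L)^{1/2}\,dt\le C_1L^{\sigma/2-1}s^2b_x^{1/2}.
\end{equation}
This is trivial if $b_x=0$. Otherwise we rescale so that $x=0$, $s=1$ and $b(0,4)=1$, and we subtract a quadratic polynomial so that $|Du|\le C$ in $B_4$. Suppose \eqref{degenerate} fails for a fixed $L$ and sequences $u_j$, $(X^j,\tau^j)$ and $\mu_j\to0$. Choose unit vectors $e_j\in\Pi_j$ such that $b_{e_j}(0,2)\le\mu_j$ for the function $u_j$. Along a subsequence, $Du_j\to Du$ locally uniformly in $B_4$, $\Pi_j\to\Pi$ and $e_j\to e\in\Pi$.

The derivatives of the limit $u$ in the directions of $\Pi^\perp+\rr e$ are affine in $B_2$. So $u\in\cU_{k-1}(B_2)$, and $b(0,2)\le1$. By (M4) we obtain a $u$-pair in $\bar B_1$ for which the left-hand side of \eqref{degenerate} is at least $C_1L^{\sigma/2-1}$. The induction hypothesis, with $\sigma/2$ in place of $\sigma$, bounds it by $CL^{\sigma/2-1}$, where $C$ does not depend on $L$. This is a contradiction if $C_1>C$.

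\textbf{Step three.} We claim that
\begin{equation}\label{nondegenerate}
\EE\sum\nolimits's^2b_{x_i}^{1/2}\le C(\mu)s.
\end{equation}
In this step constants may depend on $\mu$. Put $Z(y)=(\pi y,Du(y))\in\Pi\times\Pi\cong\rr^{2k}$. For $x\in\cN$, choose an affine map $A_x:\Pi\to\Pi$ with $|Du(y)-A_x(\pi y)|\le Cb_x$ in $B_{4s}(x)$, and define
\[
\Phi_x(z,p)=\Big(\frac{z-\pi x}{s},\frac{p-A_x(z)}{b_x}\Big),\qquad Z_x=\Phi_x\circ Z .
\]
The affine map $\Phi_x$ has determinant $(sb_x)^{-k}$. We have $|Z_x|\le C$ in $B_{4s}(x)$. The components of $Z_x$ belong to $S$, so
\begin{equation}\label{holderZ}
|Z_x(y)-Z_x(y')|\le C(|y-y'|/s)^\alpha\quad\text{in }B_{3s}(x).
\end{equation}
For a unit vector $(e',e)\in\Pi\times\Pi$, the oscillation of $(e',e)\cdot Z_x$ in $B_{2s}(x)$ is at least $2\mu|e|$, because $x\in\cN$. It is also at least $4|e'|-C|e|$. Thus the convex set $\Gamma_x=\conv Z_x(\bar B_{2s}(x))$ has width at least $c$ in every direction. Consequently it contains a closed ball $\bar B_{2c_1}(z_x)$, where $c_1>0$ does not depend on $x$.

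Choose a maximal family of points $x^j\in\cN$ whose projections are $s$-separated. It has at most $Cs^{-k}$ elements. The set $H_j=\conv Z(B_{4s}(x^j))$ has volume at most $C(sb_{x^j})^k$. Fix a ball of radius $C$ in $\rr^{2k}$ that contains the closure of $Z(B_1)$. Let $\Psi$ be the convex Alexandrov solution, with zero boundary values on this ball, of
\[
\det D^2\Psi=\sum_js^{2k}\,b_{x^j}^{-k}\,\mathbf 1_{H_j}.
\]
The right-hand side has integral at most $Cs^{2k}$. So Alexandrov's maximum principle gives $|\Psi|\le Cs$. (See \cite[Chapter 1]{G} for existence, this estimate and the comparison principle.)

Let $x\in\cN$ and choose $j$ with $|\pi x-\pi x^j|\le s$. Then $\Phi_x^{-1}(\Gamma_x)\subset H_j$ and $\mu b_{x^j}\le b(x^j,2s)\le b_x$. Let $l$ support $\Psi$ at $Z(x)$. The nonnegative convex function $\tilde\Psi=(\Psi-l)\circ\Phi_x^{-1}$ satisfies
\[
\det D^2\tilde\Psi\ge c\,(sb_x)^{2k}s^{2k}b_x^{-k}=c\,(s^2b_x^{1/2})^{2k}\quad\text{in }B_{2c_1}(z_x).
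\]
By comparison with a paraboloid, there is $z^*\in\bar B_{c_1}(z_x)$ with $\tilde\Psi(z^*)\ge g(x):=cs^2b_x^{1/2}$. By convexity, $\tilde\Psi\ge g(x)$ on the part of its domain that lies in some half-space $\{\xi\cdot(z-z^*)\ge0\}$, where $|\xi|=1$.

Since $z^*+c_1\xi\in\Gamma_x$, there is $y\in\bar B_{2s}(x)$ with $\xi\cdot(Z_x(y)-z^*)\ge c_1$. By \eqref{holderZ}, $Z_x$ maps $\bar B_{\varrho s}(y)$ into the half-space, for a small constant $\varrho$. So Lemma \ref{lem:count}(ii) applies, and it gives \eqref{nondegenerate}.

\textbf{Step four.} Let $I(s)$ now denote the left-hand side of \eqref{mart3}. We split the integral defining $I(s/L)$ at the times $T_i$. When $x_i\notin\cN$ we use \eqref{degenerate}, conditionally, and then Lemma \ref{lem:count}(i). When $x_i\in\cN$ we use $b(X_t,s/L)\le b_{x_i}$, (M1) and \eqref{nondegenerate}. We obtain
\[
I(s/L)\le C_2L^{\sigma/2-1}I(5s)+C(L)s\qquad\text{for }s\le1/10,
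\]
where $C_2$ does not depend on $L$. Fix $L$ so large that $C_2L^{\sigma/2-1}\le\frac12(5L)^{\sigma-1}$. Then $q(s)=s^{\sigma-1}I(s)$ satisfies $q(s/L)\le\frac12q(5s)+C$. It is bounded on $[1/(10L),1/2]$, and hence on $(0,1/2]$.
\end{proof}

\subsection{Construction of $u$-pairs}
The next lemma explains how $u$-pairs arise. It is a maximum principle for a function that is locally close to solutions of the equation linearized at $u$. It does not require the equation to be differentiable.

\begin{lem}\label{lem:glue}
Let $D=B_R$ and $D'=B_{R+3\rho}$. Let $u\in C^1(\bar D')$ and $w,\Theta\in C(\bar D')$, with $\Theta\ge0$. Suppose that finitely many balls $B_\rho(z_i)$, with $z_i\in\bar D$, cover $\bar D$. Suppose that for each $i$ there is a function $w^i$ on $D_i=B_{3\rho}(z_i)$ such that
\[
\|w-w^i\|_{D_i}\le\rho^2\inf_{D_i}\Theta\qquad\text{and}\qquad tw^i+\partial_eu\in S(D_i)\ \text{ for all }t\in\rr,\ e\in\rr^n.
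\]
Then for each $x\in D$ there is a $u$-pair in $\bar D'$ such that
\[
|w(x)|\le\|w\|_{\bar D'\setminus D}+C\,\EE\int_0^\tau\Theta(X_t)\,dt,
\]
where $C$ depends only on $n,\lambda,\Lambda$.
\end{lem}
\begin{proof}
Let $W^i=(w^i,Du)$, $0<s<\rho/2$ and $y\in\bar B_{2\rho}(z_i)$. Consider all admissible $X$ with $X_0=y$, and let $T$ be the exit time from $B_s(y)$. The vectors $\EE W^i(X_T)$ form a convex set. We claim that its closure contains $W^i(y)$.

Given $\xi\in\rr^{n+1}$, let $\phi$ solve $\Mp(D^2\phi)=0$ in $B_s(y)$ with boundary values $\xi\cdot W^i$. Then $\xi\cdot W^i(y)\le\phi(y)$. Since $\phi\in C^2(B_s(y))$, we have $\tr(AD^2\phi)=0$ for a Borel field $\lambda I\le A\le\Lambda I$. A diffusion with generator $\tr(AD^2)$ exists \cite[Section 2.6]{K1}. It is admissible and satisfies $\phi(y)=\xi\cdot\EE W^i(X_T)$. The claim follows by separation.

So for each $y$ there is an admissible \emph{step} from $y$ to $\partial B_s(y)$ with $|\EE W^i(X_T)-W^i(y)|<s^3$. By the continuity of $W^i$, translates of finitely many steps suffice, and there is no difficulty with measurability.

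We start at $x$ and proceed in stages. A stage begins at a point of $D$, which lies in some $B_\rho(z_i)$. It consists of steps for $W^i$, and ends with the first step whose endpoint is outside $B_{2\rho}(z_i)$. Let $\tau$ be the end of the first stage that finishes outside $D$. The process stays in $\bar D'$ up to time $\tau$. By (M1), the expected number of steps is $O(s^{-2})$ as $s\to0$, and each stage has conditional expected length at least $c\rho^2$.

During a stage, the conditional expectation of $w(X)$ changes by at most $2\rho^2\inf_{D_i}\Theta$, plus $s^3$ times the expected number of steps. Summing over the stages, we find
\[
|w(x)-\EE w(X_\tau)|\le C\,\EE\int_0^\tau\Theta(X_t)\,dt+O(s).
\]
In the same way, $Du(X_{t\wedge\tau})$ differs from the martingale $\EE[Du(X_\tau)\mid\mathcal F_t]$ by at most $O(s)$ plus the largest oscillation of $Du$ in a ball of radius $s$. We let $s\to0$ and use (M4).
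\end{proof}

\section{A local estimate between solutions of the random and the effective equation}\label{sec:local}

This section is deterministic, and $\bar F$ may be any element of $\Omega$ that does not depend on $y$. We fix exponents with
\begin{equation}\label{exponents}
0<a<\frac12,\qquad\frac a{1+a}<\theta\le\frac13,\qquad\gamma=a(1-\theta).
\end{equation}
Then $\gamma<a/(1+a)<\theta$, and $\gamma$ can be taken as close to $a/(1+a)$ as we wish.

\begin{prop}\label{prop:local}
There is $K\ge1$, depending only on $n,\lambda,\Lambda,\kappa,a,\theta$, such that the following holds. Let $N\ge K$, $\delta\ge1$ and $F\in\cG(a,\delta,N)$. Let $v$ solve $F(D^2v,y)=f(y)$ in an open set $V\subset B_N$, where $|v|\le N^3$ and $f$ has Lipschitz constant $[f]\le1$. For $B_r(x)\subset V$, put $\eta=(\delta/r)^a$ and
\begin{align*}
d(x,r)&=r^{-2}\inf\big\{\|v-u\|_{B_{r/4}(x)}:\ \bar F(D^2u)=f\text{ in }B_{r/4}(x)\big\},\\
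\beta(x,r)&=Kr[f]+r^{-2}\inf_Q\|v-Q\|_{B_r(x)},\\
h(x,r)&=1+Kr[f]+r^{-2}\inf_l\|v-l\|_{B_r(x)}.
\end{align*}
Then
\begin{equation}\label{local}
d\le K\big(\beta^\theta(h\eta)^{1-\theta}+h\eta\big).
\end{equation}
\end{prop}

We will use two consequences, which follow from $\beta\le h$ and from Young's inequality. For $r\ge\delta$ and every $t>0$,
\begin{equation}\label{local2}
d\le2Kh\,(\delta/r)^\gamma\qquad\text{and}\qquad d\le t\beta+C(t)\,h\,(\delta/r)^a .
\end{equation}

\begin{proof}
\textbf{Step one.} We first prove a crude bound, valid for any $K$ larger than a suitable constant. Let $Q$ attain the infimum in $\beta(x,r)$, and let $M=D^2Q$. Then $\|M\|\le Ch$. If $r\ge\delta$, then $h\le3N^3$, so $\|M\|\le N^4$ and $|\chi_{M,x,r}|\le Cr^2h\eta$. The last inequality also holds if $r<\delta$, since $\cE\le C$.

The function $v-Q-\chi_{M,x,r}$ is bounded by $Cr^2(\beta+h\eta)$ and satisfies the Pucci inequalities with right-hand side $f-\bar F(M)$. From \eqref{parab} and $r[f]\le\beta$ we get
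\begin{equation}\label{fM}
\|f-\bar F(M)\|_{B_r(x)}\le C(\beta+h\eta).
\end{equation}
So the solution of $\bar F(D^2u)=f$ in $B_{r/2}(x)$ with boundary values $Q$ is within $Cr^2(\beta+h\eta)$ of $Q$. Therefore $d\le C(\beta+h\eta)$, and
\begin{equation}\label{ratio}
\frac d{\beta^\theta(h\eta)^{1-\theta}+h\eta}\le C+C\Big(\frac\beta{h\eta}\Big)^{1-\theta}\le C+C\eta^{\theta-1}.
\end{equation}
In particular, this ratio has a finite supremum over the balls in $V$.

\textbf{Step two.} Suppose that the proposition fails with $K=j$ for every large integer $j$. In the $j$th counterexample, let $A_j>j$ be the supremum of the ratio in \eqref{ratio}, and choose a ball $B_r(x)$ where the ratio is at least $A_j/2$. We omit the index $j$ from $F,\bar F,v,f,x,r,Q,M,d,\beta,h,\eta$, and we pass to subsequences without comment. By \eqref{ratio},
\begin{equation}\label{small}
h\eta/\beta\to0\quad\text{and}\quad\eta\to0 .
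\end{equation}
For $z\in B_1$ and $Y\in\mathcal S_n$, define
\begin{gather*}
v_j(z)=\frac{(v-Q)(x+rz)}{\beta r^2},\qquad \chi_{j,Y}(z)=\frac{\chi_{M+\beta Y,x,r}(x+rz)}{\beta r^2},\\
G_j(Y)=\frac{\bar F(M+\beta Y)-\bar F(M)}\beta,\qquad f_j(z)=\frac{f(x+rz)-\bar F(M)}\beta .
\end{gather*}
We have $|v_j|\le1$, $[f_j]\le1/j$ and, by \eqref{fM}, $|f_j|\le C$. So $f_j$ converges to a constant $f_\infty$, and $G_j\to G$ locally uniformly. For fixed $Y$ and large $j$, we have $\|M+\beta Y\|\le C(Y)h\le N^4$. Hence $|\chi_{j,Y}|\le C(Y)h\eta/\beta\to0$.

By \eqref{diff}, the function $v_j-\frac12z\cdot Yz-\chi_{j,Y}$ satisfies the Pucci inequalities with right-hand side $f_j-G_j(Y)$. Taking $Y=0$ and using the H\"older estimate, we find that $v_j\to u$ locally uniformly in $B_1$. We identify the limit as in Evans' perturbed test function method \cite{E1}. If $u-\frac12z\cdot Yz-l$ has a strict local maximum, then $v_j-\frac12z\cdot Yz-l-\chi_{j,Y}$ has a local maximum nearby, and this gives $G(Y)\ge f_\infty$. Minima are treated in the same way. Thus $G(D^2u)=f_\infty$ in $B_1$. It follows that $u\in\cU(B_1)$ and $|Du|\le C$ in $B_{3/4}$. From now on, $b$ and $o$ refer to this function $u$.

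Let $u_j$ solve $G_j(D^2u_j)=f_j$ in $B_{1/4}$ with boundary values $v_j$. By stability and uniqueness, $u_j\to u$ uniformly in $\bar B_{1/4}$. The convergence also holds in $C^1_{\rm loc}(B_{1/4})$. Put
\[
\omega_j=\|v_j-u_j\|_{B_{1/4}},\qquad w_j=(v_j-u_j)/\omega_j .
\]
Then $\omega_j\to0$, while the choice of the ball gives
\begin{equation}\label{omega}
\beta\omega_j\ge d\ge\tfrac12A_j\beta^\theta(h\eta)^{1-\theta}.
\end{equation}
We will contradict $\|w_j\|_{B_{1/4}}=1$.

\textbf{Step three.} Fix $z\in\bar B_{1/4}$ and $0<\rho\le1/8$. Let $d',\beta',h',\eta'$ be the quantities associated with the ball $B_{\rho r}(x+rz)$. We have $\eta'=\rho^{-a}\eta$. By \eqref{quad} and the convergence of $v_j$,
\[
\limsup_j\frac{\beta'}\beta\le C\Big(\rho+\frac{b(z,\rho)}\rho\Big),\qquad\limsup_j\frac{h'}h\le C\Big(1+\frac{o(z,\rho)}\rho\Big).
\]
By the definition of $A_j$, we have $d'\le A_j(\beta'^{\,\theta}(h'\eta')^{1-\theta}+h'\eta')$. We divide by \eqref{omega}. The contribution of the term $h'\eta'$ tends to zero by \eqref{small}. We conclude that for large $j$ there is a solution $u_j^{z,\rho}$ of $G_j(D^2u_j^{z,\rho})=f_j$ in $B_{\rho/4}(z)$ with
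\begin{equation}\label{patch}
\|v_j-u_j^{z,\rho}\|_{B_{\rho/4}(z)}\le C\omega_j\rho^2\,\Theta_\rho(z),
\end{equation}
where
\[
\Theta_\rho(z)=\rho^{-\gamma}\Big(\rho+\frac{b(z,\rho)}\rho\Big)^\theta\Big(1+\frac{o(z,\rho)}\rho\Big)^{1-\theta}\le C\rho^{-3/2}.
\]
The function $w_j^{z,\rho}=(u_j^{z,\rho}-u_j)/\omega_j$ belongs to $S(B_{\rho/4}(z)\cap B_{1/4})$, and it is within $C\rho^2\Theta_\rho(z)$ of $w_j$.

\textbf{Step four.} We show that $w_j$ is small near the boundary. Fix $\rho_0$ so small that $|w_j-w_j^{z,\rho_0}|\le1/8$ for each fixed $z$ and large $j$. Let $z\in\partial B_{1/4}$. Then $|w_j^{z,\rho_0}|\le9/8$, and $|w_j^{z,\rho_0}|\le1/8$ on $\partial B_{1/4}$. The affine function $y\mapsto z\cdot(z-y)$ is at least $\frac12|y-z|^2$ in $\bar B_{1/4}$. Using it as a barrier in $B_{\rho_0/8}(z)\cap B_{1/4}$, we get
\[
|w_j(y)|\le\tfrac14+C\rho_0^{-2}|y-z|\quad\text{in this set.}
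\]
We apply this at finitely many points $z$. We obtain $\rho_1\in(0,1/8)$ such that, with $D=B_{1/4-\rho_1}$ and for large $j$,
\begin{equation}\label{layer}
|w_j|\le\tfrac12\quad\text{in }\bar B_{1/4}\setminus D .
\end{equation}

\textbf{Step five.} Let $\rho<\rho_1$, and cover $\bar D$ by finitely many balls $B_{\rho/16}(z_i)$ with $z_i\in\bar D$. The functions $w_j^{z_i,\rho}$ converge locally uniformly in $B_{\rho/4}(z_i)$ to limits $w^i$. Here we use the translation invariance of $G_j$. For $e\in\rr^n$, the function
\[
\omega_j^{-1}\big(u_j^{z_i,\rho}-u_j(\cdot-\omega_je)\big)
\]
satisfies the Pucci inequalities with a right-hand side bounded by $|e|/j$. It converges locally uniformly to $w^i+\partial_eu$. Hence $tw^i+\partial_eu\in S(B_{\rho/4}(z_i))$ for all $t$ and $e$.

By \eqref{patch} and the monotonicity of $b$ and $o$, for large $j$ we have
\[
\|w_j-w^i\|_{D_i}\le C\rho^2\inf_{D_i}\Theta_{2\rho},\qquad\text{where }D_i=B_{3\rho/16}(z_i).
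\]
We apply Lemma \ref{lem:glue}, with $\rho/16$ in place of $\rho$, at a point where $|w_j|=1$. By \eqref{layer}, there is a $u$-pair in $\bar B_{1/4}$ with
\[
\frac12\le C\,\EE\int_0^\tau\Theta_{2\rho}(X_t)\,dt .
\]
Since $\theta\le1/3$, we have $2\theta+(1-\theta)/2\le1$. We use H\"older's inequality, the bound $\EE\tau\le C$, and Proposition \ref{prop:mart} rescaled to $B_{1/2}$:
\begin{align*}
\frac12&\le C\rho^{-\gamma}\Big(\EE\int_0^\tau\Big(\rho+\frac{b(X_t,2\rho)}\rho\Big)^{1/2}dt\Big)^{2\theta}\Big(\EE\int_0^\tau\Big(1+\frac{o(X_t,2\rho)}\rho\Big)^2dt\Big)^{\frac{1-\theta}2}\\
&\le C\rho^{\theta-\gamma-2\theta\sigma}.
\end{align*}
The constant does not depend on $\rho$. Since $\theta>\gamma$, we reach a contradiction by taking first $\sigma$ and then $\rho$ small.
\end{proof}

\section{Estimates for the correctors}\label{sec:corr}

We assume (P1) and (P2), and let $\nu$ be given by \eqref{nu}. The main result of this section is:

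\begin{thm}\label{thm:corr}
Every exponent $a\in(0,\nu/(2-\nu))$ is attained. That is, \eqref{attained} holds for all $a<1/5$, and for all $a<1/3$ under (P3).
\end{thm}

It is a consequence of the following improvement of the exponent.

\begin{prop}\label{prop:improve}
If $a$ is attained, then so is every positive exponent smaller than
\[
T(a)=\frac{a(1-a)}{1+a}+\nu a .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Let $a^*$ be the supremum of the attained exponents. It is positive by Section \ref{sub:corr}, and every smaller positive exponent is attained. Proposition \ref{prop:improve} and the continuity of $T$ give $T(a^*)\le a^*$. This is equivalent to $a^*\ge\nu/(2-\nu)$.
\end{proof}

We need one concentration inequality. Let $A$ and $B$ be measurable subsets of a product of $k$ probability spaces. If each point of $A$ differs from each point of $B$ in more than $J$ coordinates, then
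\begin{equation}\label{hamming}
\pp[A]\,\pp[B]\le\exp(-J^2/k).
\end{equation}
This follows from McDiarmid's inequality \cite{M}, applied to the Hamming distance from $A$.

\begin{proof}[Proof of Proposition \ref{prop:improve}]
We may assume \eqref{normal}. Fix $\theta$ and $\gamma$ as in \eqref{exponents}, and a small $\sigma>0$. For large $R$, put
\[
N=R^{1+\sigma},\qquad\delta=R^\sigma,\qquad r=R^{1-a},\qquad\cG=\cG(a,\delta,4N).
\]
By Lemma \ref{lem:good}, $\pp[\cG]\ge1-C\exp(-R^c)$. We write $A\lesssim B$ if $A\le C(\sigma)R^{C\sigma}B$, where the constant in the exponent does not depend on $\sigma$.

The function $\zeta(y)=\frac1n\sum_i\cosh(y_i/(\sqrt\Lambda R))$ satisfies $\Mp(D^2\zeta)=R^{-2}\zeta$ and $\zeta(0)=1$. For large $R$ we have $\zeta>R^3$ outside $B_N$. Comparison with translates of $\zeta$ shows that, for $t\ge0$,
\begin{equation}\label{localize}
\Mp(D^2w)\ge R^{-2}w-t\ \text{ and }\ w\le R^3\ \text{ in }B_N(x)\quad\Longrightarrow\quad w(x)\le tR^2+1 .
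\end{equation}
The same holds with $2R$ in place of $R$ and the same $N$.

Let $\phi_R$ be the bounded solution of
\[
R^{-2}\phi_R=F(D^2\phi_R,y)\quad\text{in }\rr^n.
\]
It is obtained as a limit of solutions in balls, satisfies $|\phi_R|\le\kappa R^2$, and is unique by comparison with multiples of $\zeta$. In particular it depends continuously on $F$, and the law of $\phi_R(z)$ is the same for all $z\in\zz^n$.

\textbf{Step one.} We establish three estimates for $F\in\cG$. The corrector $\chi=\chi_{0,0,4N}$ satisfies $|\chi|\lesssim R^{2-a}$. Applying \eqref{localize} to $\pm(\phi_R-\chi)$, we obtain
\begin{equation}\label{size}
\|\phi_R\|_{B_{3N}}\lesssim R^{2-a}.
\end{equation}

Next we prove a Lipschitz estimate at large scales, by the iteration of Avellaneda and Lin \cite{AvL}. Let $x\in B_{2N}$ and $r\le\rho\le R$, and put $e(\rho)=\inf_l\|\phi_R-l\|_{B_\rho(x)}$. Let $v$ solve $F(D^2v,y)=0$ in $B_\rho(x)$ with boundary values $\phi_R$. By \eqref{size},
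\begin{equation}\label{replace}
\|v-\phi_R\|_{B_\rho(x)}\lesssim\rho^2R^{-a}\le\rho^{2-a}.
\end{equation}
We apply the second inequality in \eqref{local2} to $v$, and note that $\delta/\rho\le\delta/r\to0$ as $R\to\infty$. For any fixed $t>0$ and large $R$, we obtain a solution $u$ of $\bar F(D^2u)=0$ with
\[
\|\phi_R-u\|_{B_{\rho/4}(x)}\le2t\,e(\rho)+CR^{C\sigma}\rho^{2-a}.
\]
The $C^{1,\alpha}$ estimate for $u$ then gives, for $\mu\le1/8$,
\[
e(\mu\rho)\le C_1(\mu^{1+\alpha}+t)\,e(\rho)+CR^{C\sigma}\rho^{2-a},
\]
where $C_1$ depends only on $n,\lambda,\Lambda$. Fix $\mu$ and $t$ with $C_1(\mu^{1+\alpha}+t)\le\mu/2$. Iterating from $\rho=R$ and using \eqref{size}, we find
\begin{equation}\label{lip}
e(\rho)\lesssim\rho R^{1-a}\qquad\text{for }r\le\rho\le R .
\end{equation}
The slope of the best affine approximation at the scale $R$ is $\lesssim R^{1-a}$, and it changes by $\lesssim R^{1-a}$ from each scale $\mu^iR$ to the next. There are at most $C\log R$ scales. Hence
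\begin{equation}\label{oscphi}
\osc_{B_r(x)}\phi_R\lesssim rR^{1-a}=R^{2-2a}.
\end{equation}

Finally, take $\rho=r$. By \eqref{lip} and \eqref{replace}, the function $v$ satisfies $h(x,r)\lesssim1$. The first inequality in \eqref{local2} now yields a solution $u$ of $\bar F(D^2u)=0$ with
\begin{equation}\label{block}
\|\phi_R-u\|_{B_{r/4}(x)}\lesssim r^{2-\gamma}.
\end{equation}

\textbf{Step two.} We estimate the effect of changing the medium. Let $r\le s\le R$ and $J\ge1$, and divide $\rr^n$ into the cubes of the grid $s\zz^n$. Let $\Sigma_0$ be the closed $\ell$-neighborhood of the union of their faces. Let $\Sigma_1$ be the closed $\ell$-neighborhood of a union of at most $J$ cubes. Suppose that $F,F'\in\cG$ coincide for $y\in B_{2N}\setminus\Sigma$, where $\Sigma=\Sigma_0\cup\Sigma_1$. We claim that the corresponding solutions satisfy
\begin{equation}\label{sensitivity}
|\phi_R(0)-\phi_R'(0)|\lesssim R^2r^{-\gamma}\Big(\frac rs+\frac{J^{1/n}s}R\Big),
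\end{equation}
and that the term $r/s$ can be omitted if $\Sigma=\Sigma_1$.

We first construct a barrier. Take a Lipschitz function $0\le k\le1$ that equals $1$ within distance $r$ of $\Sigma_1$ and vanishes beyond distance $2r$. Then \eqref{abp} gives $\psi_1$ in $B_{2N}$ with $\Mp(D^2\psi_1)=-k$ and $0\le\psi_1\le CNJ^{1/n}s$.

For $\Sigma_0$, take a continuous function $0\le k_0\le1$ on $\rr$ that equals $1$ within distance $2r$ of $s\zz$ and vanishes beyond distance $3r$. Solve $\lambda\psi_0''=-k_0$ in $(-2N,2N)$ with zero boundary values. Then $0\le\psi_0\le CN^2r/s$. Put $\psi(y)=\psi_1(y)+\sum_i\psi_0(y_i)$, omitting the sum if $\Sigma=\Sigma_1$. Since $\Mp$ is subadditive, we have $\Mp(D^2\psi)\le0$ in $B_{2N}$, and $\Mp(D^2\psi)\le-1$ within distance $r$ of $\Sigma$.

Let $w=\phi_R-\phi_R'$. By \eqref{size}, \eqref{block} and $R^{-a}\le r^{-\gamma}$, there is a positive $t\lesssim r^{-\gamma}$ with two properties. First, $|w|\le tR^2$ in $B_{2N}$. Second, for each $x\in B_N$, the function $w$ is within $t(r/4)^2$ of an element of $S(B_{r/4}(x))$. We show that, for a large constant $C_2$,
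\begin{equation}\label{comparison}
w\le C_2t\psi+\zeta\quad\text{in }\bar B_{2N}.
\end{equation}
Otherwise $w-C_2t\psi-\zeta$ has a positive maximum at some point $x$. We have $x\in B_N$, since $\zeta>R^3$ outside $B_N$. If $x\notin\Sigma$, then $F=F'$ near $x$, and
\[
R^{-2}w(x)\le\Mp\big(D^2(C_2t\psi+\zeta)(x)\big)\le R^{-2}\zeta(x),
\]
which is impossible. If $x\in\Sigma$, then in $B_r(x)$ we have $\zeta\le C\zeta(x)\le Cw(x)\le CtR^2$. Therefore $\Mp(D^2(C_2t\psi+\zeta))\le-(C_2-C)t$ in this ball. This contradicts Lemma \ref{lem:max} if $C_2$ is large. So \eqref{comparison} holds. We evaluate it at $0$ and exchange $F$ and $F'$ to obtain \eqref{sensitivity}.

\textbf{Step three.} We prove that $\phi_R$ concentrates. Let $k\le C(N/s)^n$ be the number of cubes that meet $B_{3N}$, and take $J=k^{1/2}R^\sigma$. Then
\[
J^{1/n}s/R\lesssim(s/R)^{1/2}.
\]
In general we take $s=r^{2/3}R^{1/3}$, and use as coordinates the restrictions of $F$ to the parts of these cubes outside $\Sigma_0$. They are independent by (P2). Under (P3) we take $s=r$, and use as coordinates the collections of variables $\xi_z$ indexed by the half-open cubes; then $\Sigma_0$ is not needed.

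In both cases the bracket in \eqref{sensitivity} is $\lesssim(r/R)^\nu=R^{-\nu a}$. So if two media in $\cG$ differ in at most $J$ coordinates, then $|\phi_R(0)-\phi_R'(0)|<\Delta R^2$, where
\[
\Delta=CR^{-a'},\qquad a'=\gamma(1-a)+\nu a-C\sigma .
\]
We take $\sigma$ so small that $a'>0$.

Let $m_R$ be a median of $\phi_R(0)$. We apply \eqref{hamming} to the images, under the coordinate map, of the events
\[
\cG\cap\{\phi_R(0)\le m_R\}\qquad\text{and}\qquad\cG\cap\{\phi_R(0)\ge m_R+\Delta R^2\}.
\]
These images are analytic sets, hence measurable, and their probabilities are at least those of the events. The first event has probability at least $1/4$. So the second has probability at most $4\exp(-R^{2\sigma})$. The lower tail is estimated in the same way.

We now take a union bound over $\zz^n\cap B_{2N}$, and use \eqref{oscphi} between the lattice points. Since $a'<3a/2$, we conclude for small $\sigma$ that
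\begin{equation}\label{conc}
\pp\big[\|\phi_R-m_R\|_{B_N}\le2\Delta R^2\big]\ge1-C\exp(-R^c).
\end{equation}

\textbf{Step four.} It remains to estimate $m_R$. On the event in \eqref{conc}, each of the functions $w=\pm(\phi_{2R}-\phi_R-3m_R)$ satisfies
\[
\Mp(D^2w)\ge(2R)^{-2}w-\tfrac34R^{-2}|\phi_R-m_R|\ge(2R)^{-2}w-2\Delta\quad\text{in }B_N .
\]
By \eqref{localize}, $|\phi_{2R}(0)-4m_R|\le C\Delta R^2$ with probability greater than $1/2$. Therefore
\[
|(2R)^{-2}m_{2R}-R^{-2}m_R|\le CR^{-a'}.
\]
By \eqref{size}, $R^{-2}m_R\to0$. Summing over the scales $2^iR$ gives $|m_R|\le CR^{2-a'}$.

Hence, on the event in \eqref{conc}, we have $|\phi_R|\le CR^{2-a'}$ and $|F(D^2\phi_R,y)|\le CR^{-a'}$ in $B_R$. Comparing $\phi_R$ with $\chi_{0,0,R}$, we obtain $\cE(0,0,R)\le CR^{-a'}$. Bounded values of $R$ are covered by $\cE\le C$. Thus $a'$ is attained. Finally, $a'\to T(a)$ as $\gamma\to a/(1+a)$ and $\sigma\to0$.
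\end{proof}

For Theorem \ref{thm:tail} we trade part of the exponent for a better probability.

\begin{prop}\label{prop:tail}
If $a$ is attained, then for all $M$ and all $1\le\delta\le R$,
\[
\pp\big[\cE(M,0,R)>C(\delta/R)^{a/(1+a)}\big]\le C\exp(-c\delta^n).
\]
\end{prop}
\begin{proof}
Assume \eqref{normal}, and let $r$ be the integer part of $(R/\delta)^{1/(1+a)}$. Since $\cE\le C$, we may assume that $r$ is large. Consider the $k\le C(R/r)^n$ cubes of side $r$ that are centered at points $z\in r\zz^n$ and meet $B_R$. Call such a cube \emph{bad} if $\cE(0,z,nr)>Cr^{-a}$. By \eqref{attained}, this has probability at most $q=C\exp(-r^c)$.

By (P2), the cubes can be divided into $C$ families, in each of which these events are independent. If more than $\delta^n$ cubes are bad, then some family has at least $i=\lceil\delta^n/C\rceil$ bad cubes. This has probability at most
\[
C\binom kiq^i\le C(ekq/i)^i\le Ce^{-i},
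\]
because $kq/i\le Cr^{na}\exp(-r^c)$ is small.

Suppose now that at most $\delta^n$ cubes are bad, and let $\chi=\chi_{0,0,R}$. Let $C_1$ be large. By \eqref{abp} there is $\psi$ with $\Mp(D^2\psi)\le-C_1r^{-a}$ in $B_R$, $\Mp(D^2\psi)\le-C_1$ in the bad cubes, and
\[
0\le\psi\le C(R^2r^{-a}+R\delta r)\le CR^2r^{-a}.
\]
Let $x$ be a maximum point of $\chi-\psi$, and suppose that $\dist(x,\partial B_R)>r$. Since $\Mp(D^2\chi)\ge-\kappa$, the point $x$ is not in a bad cube. If $z$ is the center of its cube, then $\chi-\chi_{0,z,nr}\in S(B_r(x))$ and $|\chi_{0,z,nr}|\le Cr^{2-a}$. This contradicts Lemma \ref{lem:max}.

So $\dist(x,\partial B_R)\le r$, and \eqref{parab} gives $\chi(x)\le CRr\le CR^2r^{-a}$. It follows that $\chi\le CR^2r^{-a}$ in $B_R$. The same argument applies to $-\chi$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:tail}}\label{sec:proofs}

In this section constants may also depend on $U$ and on the Lipschitz norms of $f$ and $g$. We first pass from the local estimate to a global one.

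\begin{prop}\label{prop:global}
Assume (G1), and let $a$ and $\gamma$ be as in \eqref{exponents}. There are constants $C_0$ and $C$ such that, if $\ep\in(0,1]$, $\delta\ge1$ and $F\in\cG(a,\delta,C_0/\ep)$, then
\[
\sup_U|u^\ep-u|\le C(\ep\delta)^\gamma .
\]
\end{prop}
\begin{proof}
Since $|u^\ep|+|u|\le C$, we may assume that $\ep\delta$ is small. Write $\rho(x)=\dist(x,\partial U)$.

We begin with barriers. Choose $r_0$ so that $U$ has an exterior tangent ball of radius $2r_0$ at each $x_0\in\partial U$. Let $z$ be the center of the exterior tangent ball of radius $r_0$ at $x_0$, and put $\psi_{x_0}(x)=r_0^{-m}-|x-z|^{-m}$. For large $m$ we have, in $\bar U$,
\[
\Mp(D^2\psi_{x_0})\le0,\qquad|D\psi_{x_0}|\ge c,\qquad c|x-x_0|^2\le\psi_{x_0}\le C|x-x_0| .
\]
Hence $\Mp(D^2\psi_{x_0}^q)\le-c(q)\psi_{x_0}^{q-2}$ in $U$ for $0<q<1$. Comparison with $g(x_0)\pm C\psi_{x_0}^{1/2}$ gives
\begin{equation}\label{boundary}
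|u^\ep(x)-g(x_0)|+|u(x)-g(x_0)|\le C|x-x_0|^{1/2}.
\end{equation}
Moreover, the continuous function $\psi=\min_{x_0\in\partial U}\psi_{x_0}^{1/2-\gamma}$ satisfies
\begin{equation}\label{whitney}
0\le\psi\le C,\qquad\Mp(D^2\psi)\le-c\rho^{-3/2-\gamma}\quad\text{in }U .
\end{equation}

We apply Proposition \ref{prop:local} to $v(y)=\ep^{-2}u^\ep(\ep y)$ in $V=U/\ep$, with right-hand side $f(\ep y)$ and $N=C_0/\ep$. Its hypotheses hold if $C_0$ is large and $\ep$ is small. Let $x\in U$ satisfy $\rho=\rho(x)\ge\ep\delta$. By \eqref{boundary}, $h(x/\ep,\rho/\ep)\le C\rho^{-3/2}$. So \eqref{local2} provides a solution $u_x$ of $\bar F(D^2u_x)=f$ in $B_{\rho/4}(x)$ with
\[
\|u^\ep-u_x\|_{B_{\rho/4}(x)}\le C(\ep\delta)^\gamma\rho^{-3/2-\gamma}\,\rho^2 .
\]
We have $u_x-u\in S(B_{\rho/4}(x))$. By \eqref{whitney} and Lemma \ref{lem:max}, if $C_1$ is large, then neither of the functions $\pm(u^\ep-u)-C_1(\ep\delta)^\gamma\psi$ attains its maximum over $\bar U$ at $x$. Both maxima are therefore attained where $\rho<\ep\delta$. There \eqref{boundary} gives $|u^\ep-u|\le C(\ep\delta)^{1/2}\le C(\ep\delta)^\gamma$. Since $0\le\psi\le C$, the proof is complete.
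\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\gamma<\nu/2$. By Theorem \ref{thm:corr}, there is an attained exponent $a$ with $a/(1+a)>\gamma$. Choose $\theta$ as in \eqref{exponents} with $\gamma'=a(1-\theta)>\gamma$, and choose $\sigma>0$ with $\gamma'(1-\sigma)\ge\gamma$. By Lemma \ref{lem:good}, the event $\cG(a,C\ep^{-\sigma},C_0/\ep)$ has probability at least $1-C\exp(-\ep^{-c})$. On this event, Proposition \ref{prop:global} gives
\[
\sup_U|u^\ep-u|\le C\ep^{(1-\sigma)\gamma'}\le C\ep^\gamma .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Let $\gamma<\nu/(2+\nu)$; this bound equals $1/7$ in general and $1/5$ under (P3). By Theorem \ref{thm:corr}, we can choose an attained $a$ such that $a_1=a/(1+a)$ satisfies $a_1/(1+a_1)>\gamma$. Take $\delta=C_1\ep^{-p/n}$ with $C_1$ large. By Proposition \ref{prop:tail} and Lemma \ref{lem:good}, the event $\cG(a_1,C\delta,C_0/\ep)$ fails with probability at most
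\[
C\ep^{-C}\exp(-c\delta^n)\le C\exp(-\ep^{-p}).
\]
On this event, Proposition \ref{prop:global} with $a_1$ in place of $a$ gives $\sup_U|u^\ep-u|\le C\ep^{\gamma(1-p/n)}$.
\end{proof}

\end{document}
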